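\documentclass[reqno,11pt]{amsart}
\usepackage[letterpaper, margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks=true]{hyperref}

\title{Persistent singularities of minimal laminations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\TT}{\mathbf{T}}
\newcommand{\Sph}{\mathbf{S}}
\newcommand{\Ball}{\mathbf{B}}
\newcommand{\Cone}{\mathbf{C}}
\newcommand*\dif{\mathop{}\!\mathrm{d}}
\DeclareMathOperator{\dist}{dist}
\newcommand{\Two}{\mathrm{I\!I}}
\newcommand{\normal}{\mathbf n}
\newcommand{\rs}{\mathfrak r}
\newcommand{\dfn}[1]{\emph{#1}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{mainthm}{Theorem}
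\renewcommand{\themainthm}{\Alph{mainthm}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}
\begin{abstract}
We show that generic regularity of area-minimizing hypersurfaces fails for real homology classes in every dimension $d \geq 8$.
On the torus $\TT^d$, for almost every class, there is an open set of metrics for which the mass-minimizing lamination has singular leaves.
The proof rests on a stability theorem, of KAM type, for minimal foliations with conical singularities.
\end{abstract}

\maketitle

\section{Introduction}
A real homology class of codimension $1$ on a closed Riemannian manifold contains a cycle of least mass, which is locally the derivative of a function of least gradient.
Backus \cite[Theorem B]{Backus}, strengthening a result announced by Auer and Bangert \cite{AB01}, proved that in dimension $d \leq 7$ such a cycle is a measured Lipschitz lamination by smooth minimal hypersurfaces.
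For $d \geq 8$ the leaves can be singular, and he conjectured that the same description holds off a set of codimension $8$.
If the class is integral, the singular set is expected to disappear after a small change of the metric, and this is known for $d \leq 11$.

We prove that for real classes the singular set cannot in general be perturbed away, in any dimension $d \geq 8$.
So the restriction $d \leq 7$ in Backus's theorem remains necessary for generic metrics.

\subsection{Minimizers in a real class}
In what follows, $M$ is a closed, connected, oriented smooth manifold of dimension $d = n + 1 \geq 8$.
By Poincar\'e duality, we regard a real $n$-cycle of finite mass as a closed $1$-form with measure coefficients, and call it a \dfn{closed $1$-current}.

Let $\rho \in H^1(M, \RR)$, let $\Gamma \subset \RR$ be its group of periods, and let $\hat M \to M$ be the covering associated to $\ker \rho$, whose deck group we identify with $\Gamma$.
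A closed $1$-current in the class $\rho$ lifts to $\dif u$, where the \dfn{primitive} $u \in BV_{\mathrm{loc}}(\hat M)$ satisfies $u(\gamma x) = u(x) + \gamma$ for $\gamma \in \Gamma$.

\begin{definition}
Let $g$ be a metric on $M$.
A \dfn{minimizer} for $(g, \rho)$ is a closed $1$-current $\dif u$ of least mass in the class $\rho$.
Its \dfn{leaves} are the sets $L_t := \partial \{u > t\} \subset \hat M$, $t \in \RR$.
Its \dfn{singular points} are the images in $M$ of the singular points of the leaves.
\end{definition}

Minimizers exist by compactness in $BV$.
Their primitives have least gradient in every ball which embeds in $M$, so the leaves are locally area-minimizing.

\begin{definition}
The class $\rho$ is \dfn{$\beta$-Diophantine} if there is $c > 0$ such that
$$\dist(s\rho, H^1(M, \ZZ)) \geq cs^{-\beta} \qquad \text{for all real } s \geq 1.$$
\end{definition}

This condition does not depend on the norm on $H^1(M, \RR)$ and is invariant under scaling $\rho$.
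It implies that $\Gamma$ is dense in $\RR$.

\subsection{Failure of generic regularity}
Put $\alpha_8 := 1/3$, and $\alpha_d := 1$ for $d \geq 9$.
For $p + q = d - 2$, we write
$$\Cone^{p, q} := \{(x', x'') \in \RR^{p + 1} \times \RR^{q + 1}: q|x'|^2 = p|x''|^2\}$$
for the quadratic minimal cone, so that $\Cone^{3,3}$ is the Simons cone.

\begin{mainthm}\label{main}
Suppose that $\rho$ contains a nowhere vanishing smooth closed $1$-form, and is $\beta$-Diophantine for some $\beta < \alpha_d/2$.
Then there is a nonempty set $\mathscr U$ of smooth metrics on $M$, open in the $C^3$ topology, such that for every $g \in \mathscr U$:
\begin{enumerate}
\item The minimizer for $(g, \rho)$ is unique. Its primitive $u$ is continuous, its leaves are the sets $\{u = t\}$, and each leaf is connected and has dense image in $M$. \label{main foliation}
\item The minimizer has exactly two singular points. The tangent cones at these points are congruent to $\Cone^{d - 4, 2}$ and $\Cone^{d - 5, 3}$ respectively.
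\end{enumerate}
\end{mainthm}

On the torus, the hypotheses hold for almost every class. More generally:

\begin{corollary}\label{measure corollary}
Suppose that $M$ fibers over $\Sph^1$, and that $b_1(M) \geq 8$ if $d = 8$, or $b_1(M) \geq 4$ if $d \geq 9$.
Then Theorem \ref{main} applies to almost every class in a nonempty open cone of $H^1(M, \RR)$, and to almost every class if $M = \TT^d$.
Moreover, a single open set $\mathscr U$ works for a set of classes which is not Lebesgue null.
\end{corollary}

We compare this with what is known for integral classes.
Hardt and Simon \cite{HS} showed that the singularities of solutions of the Plateau problem in $\RR^8$ are removed by perturbing the boundary.
Smale \cite{Smale93} proved the corresponding statement for integral homology classes in dimension $8$.
This was extended to $d \leq 10$ by Chodosh, Mantoulidis, and Schulze \cite{CMS}, and to $d = 11$ by the same authors with Wang \cite{CMSW}; see also Li and Wang \cite{LW} for hypersurfaces which need not minimize.
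These results cover every multiple of an integral class.
Singular minimizers in particular metrics were constructed by Smale \cite{Smale99} and Zhang \cite{Zhang}.
In higher codimension, Liu \cite{Liu22, Liu26} found singularities which persist on open sets of metrics.
We know of no earlier example of a singularity of a mass-minimizing cycle of codimension $1$ which persists in this sense.

The proofs of generic regularity push the minimizer to one side, into a smooth hypersurface.
When the leaves of the minimizer fill $M$, such a push only transfers the singularity to a neighboring leaf.
To remove it, a perturbation must open a gap in the lamination, and we shall show that small perturbations cannot do so.

Theorem \ref{main} also limits what can be true of integral classes, and of calibrations.

\begin{corollary}\label{integral corollary}
Let $\rho$ and $\mathscr U$ be as in Theorem \ref{main}, and let $g \in \mathscr U$.
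\begin{enumerate}
\item Let $S_j$ be smooth area-minimizing integral cycles, dual to classes $\rho_j$ with $\rho_j/|\rho_j| \to \rho/|\rho|$. Then $\|\Two_{S_j}\|_{C^0} \to \infty$.
\item No continuous closed $n$-form calibrates the minimizer for $(g, \rho)$.
\end{enumerate}
\end{corollary}

Thus for a generic metric in $\mathscr U$ and $d \leq 11$, all integral minimizers are smooth by \cite[Theorem 1.2 and Remark 1.3]{CMSW}, but they satisfy no common curvature bound.

Our results do not decide generic regularity for integral classes when $d \geq 12$, and we do not claim that the bounds on $\beta$ and $b_1(M)$ are sharp.
Diophantine classes form a meager set, and we expect category and measure to give opposite answers:

\begin{conjecture}
For a residual set of pairs $(g, \rho)$, no minimizer has a singular point.
\end{conjecture}

\subsection{Stability of singular foliations}
If $p, q \geq 2$, then $\Cone^{p, q}$ is area-minimizing, and is the only singular leaf of a foliation of $\RR^d$ by area-minimizing hypersurfaces.
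The leaves are the level sets of a homogeneous $C^1$ function $U$, which we define in \S\ref{HS section} and call the \dfn{Hardt--Simon function} of the cone.
We study foliations whose singularities are of this form.

\begin{definition}\label{model}
Let $\omega$ be a nowhere vanishing smooth closed $1$-form on $M$.
Let $\Ball_3 \times \RR/\ZZ \subset M$ be an embedded tube, with coordinates $(\xi, y)$, in which $\omega = \dif y$.
Let $f \in C^1(\Ball_3 \times \RR)$ satisfy $f(\xi, y + 1) = f(\xi, y) + 1$, and $f = y$ for $|\xi| \geq 1/2$.
Let $\omega_0$ equal $\dif f$ in the tube and $\omega$ elsewhere, and let $g_0$ be a $C^{2, \alpha}$ metric.
We call $(\omega_0, g_0)$ a \dfn{$C^{2, \alpha}$ model} in the class $[\omega]$ if:
\begin{enumerate}
\item[(M1)] $\omega_0$ has finitely many zeroes $x_1, \dots, x_m$, and the critical values $t_i$ of $f$ are distinct modulo $1$. Each $x_i$ is the center of a smooth chart in which $g_0$ is euclidean and $f - t_i$ is a positive multiple of the Hardt--Simon function of a cone $\Cone_i = \Cone^{p_i, q_i}$, $p_i, q_i \geq 2$.
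\item[(M2)] Each level set of $f$ in $\overline \Ball_1 \times \RR$ is connected after removal of the critical points.
\item[(M3)] The $n$-form $\Omega := \star \omega_0/|\omega_0|$, computed using $g_0$, is weakly closed away from the $x_i$.
\end{enumerate}
\end{definition}

\begin{mainthm}\label{stability}
Let $2\beta < \alpha < \alpha_d$, and let $(\omega_0, g_0)$ be a $C^{2, \alpha}$ model in a $\beta$-Diophantine class $\rho$.
Let $g$ be a smooth metric which is close enough to $g_0$ in $C^{2, \alpha}$.
Then conclusion (\ref{main foliation}) of Theorem \ref{main} holds.
The minimizer has exactly $m$ singular points, one near each $x_i$, with tangent cones congruent to $\Cone_i$.
\end{mainthm}

\begin{mainthm}\label{existence}
Let $0 < \alpha < \alpha_d$.
Suppose that $\rho$ contains a nowhere vanishing smooth closed $1$-form, and has dense period group.
Then some positive multiple of $\rho$ contains a $C^{2, \alpha}$ model with exactly two zeroes, whose cones are $\Cone^{d - 4, 2}$ and $\Cone^{d - 5, 3}$.
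\end{mainthm}

The closest predecessor of Theorem \ref{stability} is Moser's theorem \cite{Moser} that Diophantine foliations of a flat torus by hyperplanes are stable, which Nguyen \cite{Nguyen} recently extended to higher codimension.
Large perturbations do create gaps \cite{Bangert}.
Moser and Nguyen use Newton schemes, which need many transverse derivatives of the foliation.
Those derivatives are not available to us.
For example, the leaves near the Simons cone are graphs of $t|x|^{-2} + O(|t|^{4/3})$, and this limited regularity in $t$ is inherited along the whole singular leaf, which is dense in $M$.
The exponent $\alpha_8 = 1/3$ comes from this expansion.
Furthermore, the singular points move when the metric is perturbed.

We therefore start from a minimizer and prove an a priori estimate, somewhat in the spirit of Herman's treatment of invariant curves of low regularity \cite{Herman}.
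Let $D_\varepsilon$ be the averaged distance between leaves whose labels differ by at most $\varepsilon$, divided by $\varepsilon$.
It solves the Jacobi equation up to an error $\varepsilon^\alpha$.
Following Moser, we divide one Jacobi field by another, and find that $D_{\varepsilon/2}/D_\varepsilon$ nearly solves an equation in divergence form.
The strict minimality of quadratic cones implies that the regions of high curvature contribute no more than $\varepsilon^\alpha$ to this equation.
Small divisors cost only about $\varepsilon^{-2\beta}$, and De Giorgi's iteration then shows that $D_{\varepsilon/2}/D_\varepsilon$ is within a power of $\varepsilon$ of $1$.
So $D_\varepsilon$ stays bounded as $\varepsilon \to 0$, and there are no gaps.

\subsection{Notation and conventions}
We write $\Ball_r$ for the open ball of radius $r$ about $0$ in $\RR^n$, $B_r$ for the same ball in $\RR^d$, and $B(x, r)$ for a metric ball.
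Volume is $|\cdot|$, Hausdorff measure is $\mathcal H^n$, and $\Two$ is the second fundamental form.
The notation $A \lesssim B$ means $A \leq CB$.
From \S\ref{leaves section} on, such constants depend only on the model, on $\alpha$ and $\beta$, and on fixed auxiliary choices.

Let $\kappa < \kappa'$ be the roots of $\kappa^2 - (n - 2)\kappa + (n - 1) = 0$, so that $|x|^{-\kappa}$ and $|x|^{-\kappa'}$ are the radial Jacobi fields on $\Cone^{p, q}$.
If $n = 7$, they are $2$ and $3$. If $n \geq 8$, then $\kappa \leq 3 - \sqrt 2$ and $\kappa' \geq 3 + \sqrt 2$. Therefore
\begin{equation}\label{alpha}
\alpha_d = \min\left(1, \frac{\kappa' - \kappa}{1 + \kappa}\right).
\end{equation}

\subsection{Outline of the paper}
\begin{itemize}
\item In \S\ref{models section} we construct models, proving Theorem \ref{existence}.
\item In \S\ref{leaves section} we estimate the leaves of a minimizer whose metric is near that of a model. The Diophantine condition is used there only through the density of $\Gamma$.
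\item In \S\ref{stability section} we prove Theorem \ref{stability}.
\item In \S\ref{applications section} we deduce Theorem \ref{main} and its corollaries.
\item Appendix \ref{GMT} states the known results on minimizing sets, (G1)--(G4), and on quadratic cones, (Q1)--(Q3), which are used throughout.
\end{itemize}

\section{Model foliations}\label{models section}
\subsection{The tube and its complement}\label{tube section}
Let $\omega$, the tube, $f$, and $\omega_0$ be as in Definition \ref{model}, and put
$$X := M \setminus (\Ball_1 \times \RR/\ZZ), \qquad X^+ := M \setminus (\Ball_{3/4} \times \RR/\ZZ).$$
Fix a smooth vector field $V$ on $M$ such that $\omega(V) = 1$, and $V = \partial_y$ on $\Ball_2 \times \RR/\ZZ$.
Its flow $\varphi_s$ preserves $\omega$, $X$, and $X^+$.
The lifted flow identifies $\hat M$ with the product of $\RR$ and a level set of a primitive of $\omega$, so that level set is connected.
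It stays connected when we delete the disjoint balls in which it meets the preimage of $\Ball_1 \times \RR/\ZZ$.

Fix a component $\hat Y = \overline \Ball_1 \times \RR$ of the preimage of $\overline \Ball_1 \times \RR/\ZZ$; its stabilizer is $\ZZ \subset \Gamma$.
Let $u_0$ be the primitive of $\omega_0$ which equals $f$ on $\hat Y$.
By the above, the flow identifies the preimage of $X$ with a product
\begin{equation}\label{product}
\hat X = \hat L \times \RR, \qquad \hat L := \hat X \cap \{u_0 = 0\} \text{ connected},
\end{equation}
on which $u_0$ is the second coordinate.
Each level set of $u_0$ is a copy of $\hat L$ with level sets of $f$ attached along its boundary.
In a model, it is therefore connected, and remains so after removal of the critical points.

\subsection{Regularity of the Hardt--Simon function}\label{HS section}
Let $\Cone = \Cone^{p, q}$, $P := q|x'|^2 - p|x''|^2$, and $a := 1 + \kappa$.
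Let $H_\pm \subset \{\pm P > 0\}$ be the leaves in (Q1).
The Hardt--Simon function $U$ is the function which is positively homogeneous of degree $a$, equals $\pm 1$ on $H_\pm$, and vanishes on $\Cone$.
It is smooth away from $\Cone$.

Near $\Cone \setminus 0$ we use coordinates $(z, \theta)$, where $\theta$ is the signed angle from $x$ to $\Cone$, and $z \in \Cone$ is the nearest point with $|z| = |x|$.
Fix $\alpha \in (0, \alpha_d)$.
Let $\mathscr A$ be the set of functions $h(z, \theta)$, smooth for $\theta \neq 0$, such that every $\partial_z^j (\theta \partial_\theta)^l h$ extends to a locally $C^\alpha$ function.
Then $\mathscr A$ is an algebra which is closed under composition with smooth functions.
If $h \in \theta \mathscr A$, then $\partial_\theta h \in \mathscr A$, and all $z$-derivatives of $h$ are locally $C^{1, \alpha}$.

\begin{lemma}\label{conormal}
Near $\Cone \setminus 0$, $U/\theta$ is a positive element of $\mathscr A$. In particular, $U \in C^1(\RR^d)$, and $0$ is its only critical point.
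\end{lemma}
\begin{proof}
Near infinity, $H_\pm$ is given by $\theta = \Theta(s)$, where $s := \log |x|$.
The function $\Theta$ solves an autonomous analytic second-order ODE, whose linearization at $0$ has the solutions $e^{-as}$ and $e^{-(1 + \kappa')s}$.
By (Q1), $\Theta = \pm e^{-as}(1 + \varpi(s))$ with $\varpi \to 0$, and the nonlinear terms of the ODE are $O(e^{-2as})$.
Variation of constants and (\ref{alpha}) give $\varpi, \varpi' = O(e^{-\alpha as})$, and differentiating the ODE gives the same bound for all higher derivatives.

Inverting $\Theta$ and using homogeneity, we find
$$U = \frac{|x|^a \theta}{1 + \varpi(s(\theta))}.$$
Now $\theta \partial_\theta = (\Theta/\Theta') \partial_s$, and $\Theta/\Theta'$ is bounded with all of its derivatives.
So $(\theta \partial_\theta)^l \varpi = O(|\theta|^\alpha)$ for every $l \geq 0$.
The bounds for $l$ and $l + 1$ together show that $(\theta \partial_\theta)^l \varpi \in C^\alpha$.
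\end{proof}

\subsection{Proof of Theorem \ref{existence}}
Let $\omega$ be a nowhere vanishing smooth representative of $\rho$.
Like any cooriented foliation of codimension $1$ on a closed manifold, $\ker \omega$ has an embedded closed positive transversal.
Scale $\rho$ so that this curve has period $1$.
Since $M$ is oriented, the curve has a tubular neighborhood as in Definition \ref{model}.

\subsubsection{Inserting the cones}
Modify the function $y$ in a compact subset of $\Ball_{1/2} \times (\frac 14, \frac 34)$ so as to create two nondegenerate critical points $x_1, x_2$, of indices $3$ and $4$, with distinct critical values $t_1, t_2 \in (\frac 14, \frac 34)$ \cite[Lemma 8.2]{Milnor}.
Extend the modification periodically, and call the result $f_1$.
The regular level sets of $f_1$ in $\overline \Ball_1 \times \RR$ arise from $\overline \Ball_1$ by surgeries on spheres of dimensions $2$ and $3$, which have codimension at least $2$.
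Hence all level sets are connected, and the critical ones remain so when a conical neighborhood of the critical point is deleted.

By Morse's lemma and a linear change of variables, there are disjoint charts $B_5$ about the $x_i$, contained in $\{|\xi| < 1/2\}$, in which $f_1 = t_i + \varsigma P$.
Here $\varsigma > 0$, and $(p, q)$ is $(d - 4, 2)$ or $(d - 5, 3)$.
Let $\chi(|x|)$ be smooth and nonincreasing, equal to $1$ on $B_2$ and to $0$ outside $B_3$.
By Lemma \ref{conormal}, there is $c > 0$ with $c|U| \leq |P|$ on $B_3 \setminus B_2$.
Put
$$f := t_i + \varsigma(c\chi U + (1 - \chi)P)$$
in these charts, and $f := f_1$ elsewhere.
With $r = |x|$,
$$\varsigma^{-1} r\partial_r f = ca\chi U + 2(1 - \chi)P + r\chi'(cU - P),$$
which is nonzero, with the sign of $P$, away from $\Cone$.
On $\Cone \setminus 0$ we have $\partial_\theta f > 0$.
So $f$ has no new critical points.
Moreover, the level $t_i$ is unchanged in the chart, and a homeomorphism of $B_5 \setminus \Cone$ which preserves rays, and is the identity outside $B_3$, carries the other level sets of $f_1$ to those of $f$.
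This proves (M2).

The function $f$ is smooth outside the compact sets $K_i := \Cone \cap \overline B_3$. Let $K := K_1 \cup K_2$.
By \S\ref{tube section}, the level sets of $u_0$ remain connected when the preimage of $K$ is deleted.

\subsubsection{A calibration near the cones}
Let $\normal$ be the euclidean unit normal to the level sets of $f$ in the chart $B_5$.
We seek a function $\psi$ near $K_i$ such that $e^\psi \normal$ is divergence-free.

Near $\Cone \setminus 0$, the level sets are graphs over $\Cone$.
By Lemma \ref{conormal}, their slope $\mathfrak p := -\partial_z f/\partial_\theta f$ and their second derivative $\mathfrak p' := (\partial_z + \mathfrak p \partial_\theta) \mathfrak p$ lie in $\theta \mathscr A$.
The mean curvature $\nabla \cdot \normal$ is a smooth function of $(z, \theta, \mathfrak p, \mathfrak p')$ which vanishes when the last three variables do, so it also lies in $\theta \mathscr A$.
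Since $\partial_\theta$ is normal to $\Cone$, the equation $\normal \cdot \nabla \psi = -\nabla \cdot \normal$ takes the form
\begin{equation}\label{transport}
\partial_\theta \psi = b_0 - b \cdot \partial_z \psi, \qquad b_0, b \in \theta \mathscr A.
\end{equation}
We solve (\ref{transport}) by characteristics near $\Cone \cap \{1 < |x| < 4\}$, with $\psi = 0$ on $\Cone$.
The coefficients are smooth in $z$, so all $z$-derivatives of $\psi$ are $C^1$.
Differentiating (\ref{transport}) in $z$ shows that they are all $C^2$.
One more use of (\ref{transport}) gives $\psi \in C^{2, \alpha}$.
The same bootstrap shows that $\psi$ is smooth away from $K_i$.

The level sets are minimal in $B_2$, so $\psi = 0$ for $1 < |x| < 3/2$ and $\theta$ small.
Thus $\psi$ extends by zero to a thin metric neighborhood $O_i$ of $K_i$, which is star-shaped.
On $O_i$ put
$$g_i := e^{2\psi/n} g_{\mathrm{euc}}, \qquad \Omega_i := e^\psi \iota_{\normal} (\dif x^1 \wedge \cdots \wedge \dif x^d).$$
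Then $\Omega_i = \star \omega_0/|\omega_0|$ for the metric $g_i$, and $\Omega_i$ is bounded, $C^1$, and closed on $O_i \setminus x_i$.
Its integrals over small spheres about $x_i$ tend to $0$, so all of its periods vanish.
Hence $\Omega_i$ has a smooth primitive on $O_i \setminus K_i$.
By cutting off these primitives, we obtain a closed form $\Omega'$ on $M \setminus \{x_1, x_2\}$ which is smooth outside $K$, and equals $\Omega_i$ on a smaller neighborhood $O_i'$ of $K_i$.

\subsubsection{Extending the calibration}
The rest of the proof is the construction of Calabi \cite{Calabi}; see also \cite{Sullivan, HL}.
Let $x \in M \setminus K$ have a lift $\hat x$, and let $\gamma \in \Gamma$ be small and positive.
Avoiding the preimage of $K$, follow a short transversal from $\hat x$ to the level $u_0(\hat x) + \gamma$, and then follow a path in that level to $\gamma \hat x$.
After projecting, tilting the second part slightly upward, and putting the result in general position, we obtain an embedded closed positive transversal through $x$ in $M \setminus K$.
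This transversal has a tubular neighborhood which is a product of a circle and a disk tangent to $\ker \omega_0$.
Pulling back a bump form on the disk, we obtain a smooth closed $n$-form $\Omega_x$, supported away from $K$, with $\omega_0 \wedge \Omega_x \geq 0$ everywhere and $\omega_0 \wedge \Omega_x > 0$ at $x$.

Since $M \setminus (O_1' \cup O_2')$ is compact, we can add to $\Omega'$ large multiples of finitely many $\Omega_x$ so that the sum $\Omega$ satisfies $\omega_0 \wedge \Omega > 0$ on $M \setminus \{x_1, x_2\}$.
It still equals $\Omega_i$ near $K_i$.
Choose a metric $g'$ on $M$ which equals $g_i$ near $K_i$ and is smooth outside $K$.
Define $g_0$ by three conditions: $\ker \omega_0$ and $\ker \Omega$ are orthogonal; $g_0 = g'$ on $\ker \Omega$; and on $\ker \omega_0$, $g_0$ is the multiple of $g'$ whose volume form is $\Omega$.
Then $g_0 = g_i$ near $K_i$, and $g_0$ is smooth outside $K$, so $g_0 \in C^{2, \alpha}(M)$.
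Conditions (M1) and (M3) hold by construction, and Theorem \ref{existence} is proved.

\section{Estimates on the leaves}\label{leaves section}
In this section and the next, we assume the hypotheses of Theorem \ref{stability}.
Since $\kappa + \kappa' = n - 2$, (\ref{alpha}) allows us to fix $\lambda$ with
\begin{equation}\label{lambda}
\kappa < \lambda < \kappa', \qquad 2 + 2\lambda + \alpha(1 + \lambda) < n.
\end{equation}

We fix a smooth background metric $g_*$ which is euclidean in the charts about the $x_i$, and for which $V$ is the unit normal to $\ker \omega$ on $X^+$.
On $X^+$, $V$ is then locally a gradient field of unit length, so its orbits are geodesics.
Distances, gradients, curvatures, and measures refer to $g_*$, while minimality refers to $g$.

We normalize primitives of minimizers by $\int_M (u - u_0) = 0$.
A statement holds \dfn{for $g$ near $g_0$} if it holds, with uniform constants, for all smooth $g$ in some $C^{2, \alpha}$ neighborhood of $g_0$ and all minimizers for $(g, \rho)$.
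We prove such statements by contradiction.
An \dfn{approximating sequence} consists of smooth metrics $g_j \to g_0$ in $C^{2, \alpha}$, and minimizers $\dif u_j$ for $(g_j, \rho)$, with leaves $L^j_t$.
We pass to subsequences without comment.

\subsection{Convergence to the model}
\begin{lemma}\label{model unique}
The only minimizer for $(g_0, \rho)$ is $\omega_0$.
\end{lemma}
\begin{proof}
Any competitor has the form $\dif u = \omega_0 + \dif v$ with $v \in BV(M)$.
Let $\chi_r$ vanish within distance $r$ of the $x_i$, equal $1$ beyond distance $2r$, and satisfy $|\dif \chi_r| \lesssim 1/r$.
Since $v \in L^{d/(d - 1)}$, H\"older's inequality gives $\int |v| |\dif \chi_r| \to 0$.
So (M3) implies $\int \dif v \wedge \Omega = 0$.
Thus the $g_0$-mass of $\dif u$ is at least $\int \dif u \wedge \Omega = \int \omega_0 \wedge \Omega$, which is the $g_0$-mass of $\omega_0$.

If equality holds, then $\dif u$ is a nonnegative measure times $\omega_0/|\omega_0|$.
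So in any $C^1$ coordinate box whose last coordinate is $u_0$, $u$ is a nondecreasing function of $u_0$.
The regular parts of the level sets of $u_0$ are connected, so $u = \phi \circ u_0$ for a single nondecreasing $\phi$.
We have $\phi(t + \gamma) = \phi(t) + \gamma$ for $\gamma$ in the dense group $\Gamma$, which forces $\phi(t) - t$ to be constant.
\end{proof}

\begin{lemma}\label{convergence}
Along an approximating sequence, if $\tau_j \to t$, then $\{u_j > \tau_j\}$ and $\{u_j \geq \tau_j\}$ converge to $\{u_0 > t\}$ in the sense of (G3).
Moreover, $|u_0 - t| \to 0$ on $\partial\{u_j > t\} \cup \partial \{u_j \geq t\}$, uniformly in $t$.
\end{lemma}
\begin{proof}
The functions $u_j - u_0$ are bounded in $BV(M)$.
By lower semicontinuity of mass and Lemma \ref{model unique}, they tend to $0$ in $L^1(M)$.
The level sets of $u_0$ are null, so the first claim follows from (G1) and (G3).

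For the second, let $z_j$ lie on one of the two boundaries at level $\tau_j$.
After applying deck transformations, we may assume $z_j \to z$.
By (G2), each of $\{u_j \geq \tau_j\}$ and $\{u_j \leq \tau_j\}$ occupies a definite volume near $z$, so $\tau_j$ is bounded.
The first claim now gives $u_0(z_j) - \tau_j \to 0$.
\end{proof}

We record three consequences, for $g$ near $g_0$.
\begin{enumerate}
\item[(L1)] Each orbit of $V$ in the preimage of $X^+$ meets each leaf exactly once. So there is a function $w$ on $X^+$ such that
$$\Pi(x) := \varphi_{w(x)}(x) \in L_{u_0(x)}$$
for all $x$ in that preimage. As $g \to g_0$, $w$ and its gradient along $\ker \omega$ tend to $0$ uniformly.
\item[(L2)] The sets $\Sigma_t := L_t \cap \hat Y$ are compact, and $\mathcal H^n(\Sigma_t) \lesssim 1$.
\item[(L3)] The sets $L_t$ and $\partial \{u \geq t\}$ are connected.
\end{enumerate}
The first two follow from Lemma \ref{convergence}, (G2), and (G3), since by equivariance it is enough to work in a compact subset of $\hat M$.
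For (L3), note that the part of either set in $\hat X$ is a graph over $\hat L$.
If (L3) failed, there would thus be a nonempty compact relatively open subset in the interior of $\hat Y$.
Along an approximating sequence, the convergence is with one sheet on the regular part of a level set of $f$, which is connected by (M2).
So these subsets would shrink to a point, contradicting (G2).

\subsection{Blowups}
Call a hypersurface of $\RR^d$ \dfn{standard} if it is congruent to one of the cones $\Cone_i$, or to a smooth leaf of its Hardt--Simon foliation.
The next two lemmas are in the spirit of the regularity theorem of Edelen and Spolaor \cite{ES}; we derive what we need from the Liouville theorem (Q3).

\begin{lemma}\label{blowup}
Along an approximating sequence, let $z_j \in L^j_{\tau_j}$ and $s_j \to 0$.
Then every limit of the rescalings of $L^j_{\tau_j}$ by $1/s_j$ about $z_j$ is a hyperplane or is standard.
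\end{lemma}
\begin{proof}
We may assume that $z_j$ converges.
If the limit is not a critical point of $u_0$, (G3) gives a hyperplane.
Otherwise we work in the chart about some $x_i$, where $E_j := \{u_j > \tau_j\}$ converges to one side $E_+$ of $\Cone_i$.
Put
$$\Delta(E) := \min_{O \in O(d)} |(E \mathbin{\triangle} OE_+) \cap B_1|.$$
By (Q2), there is $\epsilon > 0$ such that every minimizing cone $E$ with vertex $0$ and $\Delta(E) \leq \epsilon$ has $\Delta(E) = 0$.

Fix a small $r_0 > 0$.
Let $\sigma_j \geq s_j$ be the least number such that $\Delta((E_j - z_j)/s) \leq \epsilon$ for all $s \in [\sigma_j, r_0]$.
Then $\sigma_j \to 0$.
Let $E$ be a limit of $(E_j - z_j)/\sigma_j$.
The tangent cones of $E$ at infinity satisfy $\Delta \leq \epsilon$, so they are rotations of $E_+$, and $\partial E$ is standard by (Q3).
If $\sigma_j/s_j$ is bounded, we are done.
If $\sigma_j/s_j \to \infty$, then $\Delta(E) = \epsilon$, so $E$ is not a cone with vertex $0$.
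Then $0$ is a regular point of $\partial E$, and by (G3) the limit at scale $s_j$ is a hyperplane.
\end{proof}

For $x \in L_t$, let $\rs(x)$ be the regularity scale of $L_t$ at $x$, defined in Appendix \ref{GMT}.

\begin{lemma}\label{small set}
For $g$ near $g_0$, $t \in \RR$, and $s > 0$, we have $\mathcal H^n(\Sigma_t \cap \{\rs \leq s\}) \lesssim s^n$.
\end{lemma}
\begin{proof}
By (L2) and (G2), it is enough to show that $\dist(x, x') \lesssim \max(\rs(x), \rs(x'))$ for $x, x' \in \Sigma_t$.
Suppose that this fails for points $z_j, z_j'$ along an approximating sequence, with $t \in [0, 1]$.
Both regularity scales tend to $0$, so both points converge to critical points of $f$ on the same level.
By (M1) these critical points coincide, so $s_j := \dist(z_j, z_j') \to 0$.
The limit at scale $s_j$ then has two singular points, contradicting Lemma \ref{blowup}.
\end{proof}

\subsection{The distance between leaves}
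We first fix a way of writing one leaf as a graph over another.
Let $\zeta: M \to [0, 1]$ be smooth, supported in $X^+$, and equal to $1$ near $X$.
On the regular part of $L_t$, let $\normal$ be the unit normal pointing into $\{u > t\}$, and put
$$N := \zeta V + (1 - \zeta)\normal, \qquad \Psi(x, h) := \exp_x(hN(x)).$$
By (L1), $N$ is close to $\normal$. For $x \in \hat X$ we have $\Psi(x, h) = \varphi_h(x)$.

The $g$-area of the graph $x \mapsto \Psi(x, h(x))$ has the form $\int F(x, h, \nabla h) \dif \mathcal H^n$.
Rescale about a point $x$ so that $\rs(x) = 1$.
Then $L_t$ is bounded in $C^{3, \alpha}$ near $x$ by Schauder estimates, and $g$ is bounded in $C^{2, \alpha}$.
Therefore, near $x$ and for $|h| + |p|$ small,
\begin{equation}\label{lagrangian}
\nabla^2_{(h, p)} F(\cdot, h, p) \text{ is bounded in } C^\alpha \text{ in all variables, and } F_{pp} \text{ is uniformly positive.}
\end{equation}

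\begin{lemma}\label{graphs}
There are $c, e_0 > 0$ such that the following holds for $g$ near $g_0$.
Let $x \in L_t$, $r := \rs(x) > 0$, and $\dist(x, L_{t + s}) \leq e_0 r$.
Then for each $z \in L_t \cap B(x, cr)$ there is exactly one $h_s(z) \in (-cr, cr)$ with $\Psi(z, h_s(z)) \in L_{t + s}$, and
$$|h_s| + r|\nabla h_s| \lesssim \dist(x, L_{t + s}).$$
If the hypothesis also holds for some $s' \leq s$, then $v := h_s - h_{s'}$ satisfies $v \geq 0$ and $|\nabla v| \lesssim v/r$.
\end{lemma}
\begin{proof}
Rescale so that $r = 1$, and consider a sequence of configurations with $\dist(x, L_{t + s}) \to 0$.
In the limit, the second leaf lies on one side of the first, and touches it at a regular point of the first.
By (G4), the two limits agree near that point.
So by (G3), if $e_0$ is small, then $L_{t + s}$ is a single graph over a definite neighborhood of $x$ in $L_t$, small in $C^2$.
The difference $v$ of two such graphs is nonnegative, because superlevel sets are nested.
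By (\ref{lagrangian}), it solves a linear uniformly elliptic equation in divergence form, with coefficients bounded in $C^\alpha$.
The Harnack inequality and Schauder estimates \cite[Theorems 8.20 and 8.32]{GT} give the bound on $\nabla v$.
Applied to $|h_s| = |h_s - h_0|$, they give the other bound.
\end{proof}

For $x \in X$ and $s \in \RR$, put
$$W_x(s) := s + w(\varphi_s x).$$
Thus $W_x(s)$ is the time at which the orbit of a lift $\hat x$ meets the leaf with label $u_0(\hat x) + s$.
The function $W_x$ is nondecreasing, and
\begin{equation}\label{cocycle}
W_{\varphi_\tau x}(s) = W_x(s + \tau) - \tau, \qquad h_s(\Pi(\hat x)) = W_x(s) - W_x(0),
\end{equation}
the second identity holding whenever $h_s$ is defined at $\Pi(\hat x)$.
The next estimate says that two leaves cannot separate near a singular point unless they have already separated in $X$.

\begin{proposition}\label{gap}
There is $s_0 > 0$ such that for $g$ near $g_0$, $|s| \leq s_0$, and $x \in L_t$,
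$$\rs(x)^\lambda \dist(x, L_{t + s}) \lesssim \sup_{z \in X} |W_z(s) - W_z(0)|.$$
\end{proposition}
\begin{proof}
This is clear for $x \in \hat X$, so by equivariance we may assume $x \in \Sigma_t$ and $t \in [0, 1]$.
Suppose that it fails along an approximating sequence, for leaves $L_j, L_j'$ whose labels have the same limit.
Let $m_j > 0$ be the maximum of the left side over $L_j \cap \hat Y$, attained at $z_j$.
Thus $m_j$ exceeds $j$ times the right side.
Put $r_j := \rs(z_j)$ and $d_j := \dist(z_j, L_j')$. By Lemma \ref{convergence}, $d_j \to 0$.

Suppose that $z_j$ converges to a regular point of $f$.
By (M2), we can join that point to $\hat X$ by a path in the regular part of its level set.
Integrating the bound $|\nabla h_s| \lesssim |h_s|$ of Lemma \ref{graphs} along nearby paths in $L_j$, we bound $m_j$ by a constant times the right side, a contradiction.

So $z_j$ converges to a critical point, and $r_j \to 0$.
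We claim that $d_j/r_j$ is bounded.
Indeed, the limit of $L_j$ at scale $d_j$ about $z_j$ has regular points in $B_{1/2}$.
So there are points of $L_j$ at distance at least $d_j/2$ from $L_j'$ at which $\rs \geq cd_j$, with $c > 0$ independent of $j$.
The maximality of $z_j$ now gives the claim.

Rescale by $1/r_j$ about $z_j$, so that $L_j \to S$, $L_j' \to S'$, and $d_j/r_j \to d_\infty$.
The regularity scale $\rs_S$ of $S$ equals $1$ at the origin, so $S$ is standard by Lemma \ref{blowup}.
In particular, $\rs_S(x)$ is comparable to $|x|$ at infinity.
By maximality, on any fixed ball and for $j$ large, the rescaled leaves satisfy
\begin{equation}\label{rescaled gap}
\dist(x, L_j') \leq (d_j/r_j) \rs(x)^{-\lambda} \qquad \text{for } x \in L_j.
\end{equation}

If $d_\infty > 0$, then $S' \neq S$, and $\dist(x, S') = O(|x|^{-\lambda})$ at infinity in $S$.
By Lemma \ref{blowup}, $S'$ is a hyperplane or is standard, so it must be asymptotic to the same cone as $S$, with the same vertex.
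Then $S$ and $S'$ are distinct leaves of one Hardt--Simon foliation.
By (Q1) their distance is comparable to $|x|^{-\kappa}$, which contradicts $\lambda > \kappa$.

If $d_\infty = 0$, we write $L_j'$ as a graph over compact subsets of the regular part of $L_j$, and divide the height by $d_j/r_j$.
By Lemma \ref{graphs} and (\ref{rescaled gap}), in the limit we obtain a Jacobi field $v$ on the regular part of $S$, with $0 \leq v \leq \rs_S^{-\lambda}$ and $v(0) = 1$.
Move the origin to the vertex of the asymptotic cone of $S$.
If $S$ is the cone, then the average of $v$ over the link is $c|x|^{-\kappa} + c'|x|^{-\kappa'}$.
Since $\kappa < \lambda < \kappa'$, both coefficients vanish, so $v = 0$.
If $S$ is smooth, then $|x \cdot \normal|$ is a positive Jacobi field, comparable to $|x|^{-\kappa}$ at infinity.
The quotient $v/|x \cdot \normal|$ obeys the maximum principle and tends to $0$ at infinity, so again $v = 0$.
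Both cases are contradictions.
\end{proof}

\section{Stability of the foliation}\label{stability section}
\subsection{A Poincar\'e inequality}
Write $\nabla_L$ for the gradient along $\ker \omega$ on $X$.
The following lemma is the only place where small divisors appear.

\begin{lemma}\label{poincare}
Let $v$ be a Lipschitz function on $X$ which vanishes on a set of volume at least $|X|/2$. Then for $0 < \tau \leq 1$,
$$\int_X v^2 \lesssim \tau^{-2\beta} \int_X |\nabla_L v|^2 + \tau^2 \int_X |Vv|^2.$$
\end{lemma}
\begin{proof}
Lift $v$ to a function $v(z, t)$ on the product (\ref{product}).
Let $P_0 \subset \hat L$ be the annulus $(\Ball_2 \setminus \Ball_1) \times \{0\}$ adjacent to $\hat Y$, and let $v_0(t)$ be the average of $v(\cdot, t)$ over $P_0$.
Then $v_0$ has period $1$, and $\int_0^1 |v_0'|^2 \lesssim \int_X |Vv|^2$.

Let $\gamma_1, \dots, \gamma_b$ be the periods of $\rho$ on a basis of $H_1(M, \ZZ)$ modulo torsion, and put $P_l := \varphi_{-\gamma_l}(\gamma_l P_0) \subset \hat L$.
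Since $v$ is $\Gamma$-invariant, the average of $v(\cdot, t)$ over $P_l$, for the measure transported from $P_0$, is $v_0(t - \gamma_l)$.
Since $\Gamma$ is dense, $X$ is compact, and $\hat L$ is connected, there is a connected compact Lipschitz domain $P \subset \hat L$ which contains all the $P_l$, and such that $P \times [0, 1]$ projects onto $X$.
Apply the usual Poincar\'e inequality on $P$ for each $t$, and integrate over $[0, 1]$:
\begin{equation}\label{local poincare}
\int_0^1 \int_P |v - v_0(t)|^2 \dif z \dif t + \sum_{l = 1}^b \int_0^1 |v_0(t - \gamma_l) - v_0(t)|^2 \dif t \lesssim \int_X |\nabla_L v|^2.
\end{equation}

By the Diophantine condition, $\sum_l |e^{2\pi ik\gamma_l} - 1|^2 \gtrsim |k|^{-2\beta}$ for nonzero integers $k$.
We use this and (\ref{local poincare}) for the Fourier coefficients of $v_0$ with $0 < |k| \leq 1/\tau$, and the bound on $v_0'$ for those with $|k| > 1/\tau$.
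It follows that $\int_0^1 |v_0 - c|^2$ is bounded by a multiple of the right side of the asserted inequality, where $c$ is the mean of $v_0$.
By (\ref{local poincare}), so is $\int_X |v - c|^2$.
Finally, $c^2 |X|/2 \leq \int_X |v - c|^2$ by the hypothesis on $v$.
\end{proof}

\subsection{The averaged distance}
For $\varepsilon > 0$ and $x \in X$, define
\begin{equation}\label{D}
D_\varepsilon(x) := \frac{1}{\varepsilon^2} \int_0^\varepsilon (W_x(s) - W_x(-s)) \dif s = \frac{1}{\varepsilon^2} \int_\RR (\varepsilon - |s|)_+ \dif W_x(s).
\end{equation}
By (\ref{cocycle}), $\tau \mapsto D_\varepsilon(\varphi_\tau x)$ is the convolution of the positive measure $\dif W_x$ with a tent function of integral $1$.

\begin{proposition}\label{step}
There are $\delta, \varepsilon_0 > 0$ such that the following holds for $g$ near $g_0$.
If $0 < \varepsilon \leq \varepsilon_0$ and $1/2 \leq D_\varepsilon \leq 2$ on $X$, then
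$$\left|\frac{D_{\varepsilon/2}}{D_\varepsilon} - 1\right| \lesssim \varepsilon^\delta \qquad \text{on } X.$$
\end{proposition}

The proof occupies the remainder of this subsection.
Put $D := D_\varepsilon$, $D' := D_{\varepsilon/2}$, and $R := D'/D$. By (\ref{D}), $0 \leq R \leq 4$.

\subsubsection{Extension into the tube}
The tents centered at $-\varepsilon$, $0$, $\varepsilon$ sum to $1/\varepsilon$ on $[-\varepsilon, \varepsilon]$.
So the hypothesis $D \leq 2$ gives
\begin{equation}\label{increment}
W_x(\varepsilon) - W_x(-\varepsilon) \leq 6\varepsilon.
\end{equation}
Along each orbit, $VD = \varepsilon^{-2}(W(\varepsilon) - 2W(0) + W(-\varepsilon))$ almost everywhere, and similarly for $D'$. Hence
\begin{equation}\label{transverse bound}
|VR| \lesssim 1/\varepsilon \qquad \text{on } X.
\end{equation}

By (\ref{increment}) and Proposition \ref{gap}, $\dist(x, L_{t + s}) \lesssim \varepsilon \rs(x)^{-\lambda}$ for $x \in L_t$ and $|s| \leq \varepsilon$.
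Let $\sigma := (C_0 \varepsilon)^{1/(1 + \lambda)}$, where $C_0$ is so large that Lemma \ref{graphs} applies wherever $\rs > \sigma$.
We take $\varepsilon_0$ so small that $\rs > 3\sigma$ on $L_t \cap \hat X$.
Then for $|s| \leq \varepsilon$, $h_s$ is defined on $L_t \cap \{\rs > \sigma\}$, and
\begin{equation}\label{e}
\frac{|h_s|}{\rs} + |\nabla h_s| \lesssim e := \varepsilon \rs^{-1 - \lambda}.
\end{equation}

Put $v_s := h_s - h_{-s}$, and on $L_t \cap \{\rs > \sigma\}$ define
$$D := \frac{1}{\varepsilon^2} \int_0^\varepsilon v_s \dif s, \qquad D' := \frac{4}{\varepsilon^2} \int_0^{\varepsilon/2} v_s \dif s.$$
By (\ref{cocycle}), these agree with the earlier definitions when we use $\Pi$ to identify $\hat X \cap \{u_0 = t\}$ with $\hat X \cap L_t$.
We make this identification from now on; by (L1) it distorts lengths and areas by bounded factors.
Lemma \ref{graphs} and (\ref{e}) give
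\begin{equation}\label{tangential bound}
0 \leq D' \leq 4D \lesssim \rs^{-\lambda}, \qquad |\nabla D| + |\nabla D'| \lesssim D/\rs, \qquad |\nabla R| \lesssim 1/\rs.
\end{equation}
In particular, on each component of $L_t \cap \{\rs > \sigma\}$, $D$ is positive or identically zero; in the latter case we set $R := 0$.
By (\ref{transverse bound}) and (\ref{tangential bound}), $R$ is Lipschitz on $X$.

By Lemma \ref{small set} and (\ref{lambda}), we have
\begin{equation}\label{error integral}
\int_{\Sigma_t \cap \{\rs > \sigma\}} e^\alpha D^2 \rs^{-2} \dif \mathcal H^n \lesssim \varepsilon^\alpha \int_{\Sigma_t} \rs^{-2 - 2\lambda - \alpha(1 + \lambda)} \dif \mathcal H^n \lesssim \varepsilon^\alpha.
\end{equation}

\subsubsection{The equation for the quotient}
Let $A, b, c$ be the values of $F_{pp}, F_{hp}, F_{hh}$ at $(x, 0, 0)$.
The second variation of the $g$-area of $L_t$ is
$$Q(v, \psi) := \int_{L_t} \big(A\nabla v \cdot \nabla \psi + b \cdot \nabla(v\psi) + cv\psi\big) \dif \mathcal H^n.$$
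Let $\psi$ be Lipschitz, with compact support in $L_t \cap \{\rs > \sigma\}$.
Subtract the weak Euler--Lagrange equations of $h_s$ and $h_{-s}$.
The result is the equation $Q(v_s, \psi) = 0$, except that the second derivatives of $F$ are averaged over the segment from $(h_{-s}, \nabla h_{-s})$ to $(h_s, \nabla h_s)$.
By (\ref{lagrangian}) and (\ref{e}), this changes $A$, $\rs b$, and $\rs^2 c$ by $O(e^\alpha)$.
Since $|\nabla v_s| \lesssim v_s/\rs$, integrating in $s$ gives
$$|Q(D, \psi)| + |Q(D', \psi)| \lesssim \int_{L_t} e^\alpha \frac{D}{\rs} \left(|\nabla \psi| + \frac{|\psi|}{\rs}\right) \dif \mathcal H^n.$$
In the difference $Q(D', D\psi) - Q(D, D'\psi)$, the terms involving $b$ and $c$ cancel, and what remains is $\int A(D\nabla D' - D'\nabla D) \cdot \nabla \psi$.
Using (\ref{tangential bound}), we conclude that
\begin{equation}\label{quotient equation}
\left|\int_{L_t} D^2 A\nabla R \cdot \nabla \psi \dif \mathcal H^n\right| \lesssim \int_{L_t} e^\alpha \frac{D^2}{\rs} \left(|\nabla \psi| + \frac{|\psi|}{\rs}\right) \dif \mathcal H^n.
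\end{equation}

\subsubsection{An energy estimate}
Let $\mathscr L := \{(t, x): x \in L_t\}$, with the measure $\dif t \dif \mathcal H^n$.
The group $\Gamma$ acts on $\mathscr L$, and preserves this measure and all of the coefficients in (\ref{quotient equation}).
Up to null sets, $\mathscr L/\Gamma$ is the disjoint union of $X$ and the sets $\Sigma_t$, $t \in [0, 1)$, where $\partial \Sigma_t$ is attached to $\partial \Ball_1 \times \{t\} \subset X$.

Let $k \in \RR$ and $0 < \eta \leq 1$. Put
$$G := \min((R - k)_+, \eta), \qquad \mu(k) := |X \cap \{R > k\}|, \qquad I_k := \Big\{t \in [0, 1): \max_{\partial \Sigma_t} R > k\Big\}.$$
Let $\chi := \min(1, (\rs/\sigma - 2)_+)$.
Define a function $\psi$ on $\mathscr L/\Gamma$ by $\psi := G$ on $X$, $\psi := \chi G$ on $\Sigma_t$ for $t \in I_k$, and $\psi := 0$ on the other $\Sigma_t$.
Its lift is locally Lipschitz on each leaf.

Choose a nonnegative $\phi \in C^\infty_c(\hat M)$ whose $\Gamma$-translates sum to $1$.
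Apply (\ref{quotient equation}) to $\phi \psi$, and integrate over $t \in \RR$.
The translates of $\nabla \phi$ sum to $0$, and their lengths have bounded sum.
So (\ref{quotient equation}) holds for $\psi$, with both integrals taken over $\mathscr L/\Gamma$.

We estimate the terms.
On $X$, the left integrand is at least a constant times $|\nabla_L G|^2$.
By (\ref{tangential bound}), the contribution of $X$ to the right side is $O(\varepsilon^\alpha \mu(k))$.
On $\Sigma_t$ with $t \in I_k$, the left integrand is
$$\chi D^2 A\nabla R \cdot \nabla G + GD^2 A\nabla R \cdot \nabla \chi.$$
The first term is nonnegative.
The second is supported where $2\sigma \leq \rs \leq 3\sigma$.
There $e \gtrsim 1$ and $|\nabla \chi| \lesssim 1/\rs$, so this term is $O(e^\alpha D^2 \rs^{-2})$.
The right integrand obeys the same bound.
By (\ref{error integral}), we obtain
$$\int_X |\nabla_L G|^2 \lesssim \varepsilon^\alpha (\mu(k) + |I_k|).$$
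If $t \in I_k$, then by (\ref{tangential bound}), $R > k - \eta$ on a subset of $(\Ball_2 \setminus \Ball_1) \times \{t\}$ of area $\gtrsim \eta^n$.
So $|I_k| \lesssim \eta^{-n} \mu(k - \eta)$, and
\begin{equation}\label{energy}
\int_X |\nabla_L G|^2 \lesssim \varepsilon^\alpha \eta^{-n} \mu(k - \eta).
\end{equation}

\subsubsection{Iteration on the level sets}
Set
$$\delta := \frac{\alpha - 2\beta}{n + 6}, \qquad \eta := \varepsilon^\delta, \qquad \tau := \varepsilon^{1 + 2\delta}.$$
Let $k_0$ be a median of $R$ on $X$, and $k \geq k_0$.
Then Lemma \ref{poincare} applies to $G$, and $\int_X |VG|^2 \lesssim \varepsilon^{-2} \mu(k)$ by (\ref{transverse bound}).
Together with (\ref{energy}), this gives
$$\mu(k + \eta) \leq \eta^{-2} \int_X G^2 \lesssim \left(\tau^{-2\beta} \varepsilon^\alpha \eta^{-n - 2} + \tau^2 \varepsilon^{-2} \eta^{-2}\right) \mu(k - \eta).$$
The two terms in parentheses are $\varepsilon^{(4 - 4\beta)\delta}$ and $\varepsilon^{2\delta}$. Since $\beta < 1/2$,
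$$\mu(k + \eta) \lesssim \varepsilon^{2\delta} \mu(k - \eta).$$
Fix an integer $J$ with $2J\delta > 1 + (n + 1)\delta$.
Iterating $J$ times, we get $\mu(k_0 + 2J\eta) \lesssim \varepsilon^{2J\delta}$.
If $R > k_0 + (2J + 1)\eta$ at some point of $X$, then (\ref{transverse bound}) and (\ref{tangential bound}) imply $\mu(k_0 + 2J\eta) \gtrsim \varepsilon \eta^{n + 1}$.
This is impossible if $\varepsilon_0$ is small.
The same argument applies to $-R$, so $|R - k_0| \lesssim \varepsilon^\delta$ on $X$.

Finally, let $x \in \partial X$. The orbit of $x$ has period $1$, so $W_x(s + 1) = W_x(s) + 1$.
By (\ref{D}), both $D$ and $D'$ have integral $1$ over this orbit.
So $R = 1$ somewhere, and Proposition \ref{step} follows.

\subsection{Proof of Theorem \ref{stability}}
\subsubsection{Absence of gaps}
Let $C$ be the constant in Proposition \ref{step}.
Choose $\varepsilon_1 \leq \varepsilon_0$ so small that $\sum_{j \geq 0} C(2^{-j} \varepsilon_1)^\delta \leq 1/10$.
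By (L1), if $g$ is close enough to $g_0$, then $|D_{\varepsilon_1} - 1| \leq 1/10$ on $X$.
By induction, Proposition \ref{step} gives $1/2 \leq D_{2^{-j} \varepsilon_1} \leq 2$ on $X$ for every $j$.
Letting $j \to \infty$ in (\ref{D}), we see that the measure $\dif W_x$ has a density in $[1/2, 2]$. That is,
\begin{equation}\label{bilipschitz}
\tfrac 12 (s - s') \leq W_x(s) - W_x(s') \leq 2(s - s') \qquad \text{for } x \in X, \ s' \leq s.
\end{equation}

By the lower bound, leaves with different labels are different.
By (L3) and (G4), they are disjoint.
So the open representatives $E_t$ of $\{u > t\}$ satisfy $\overline{E_{t'}} \subset E_t$ for $t' > t$, and $u = \sup\{t: x \in E_t\}$ is continuous.

By the upper bound, $\partial \{u \geq t\}$, which is the limit of $L_{t'}$ as $t' \uparrow t$, agrees with $L_t$ in $\hat X$.
By (L3) and (G4), the two boundaries are equal, and $\{u \geq t\}$ agrees with $\{u > t\}$ near them up to a null set.
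So $\{u = t\}$ has zero perimeter, and is null since $\hat M$ is connected.
Therefore $t \mapsto E_t$ is continuous in the sense of (G3).

Clearly $L_t \subseteq \{u = t\}$.
If $u(x) = t$ and $x \notin L_t$, then by this continuity a fixed ball about $x$ would miss $L_{t'}$ for all $t'$ near $t$, and $u$ would equal $t$ on that ball.
Thus $L_t = \{u = t\}$.
Since $u$ is not constant on any ball, $u^{-1}(t + \Gamma)$ is dense in $\hat M$, so every leaf has dense image in $M$.

\subsubsection{Uniqueness}
Let $u, u'$ be primitives of two minimizers, and add constants so that $u(x) = u'(x) = 0$ at some point $x$.
The functions $\max(u, u')$ and $\min(u, u')$ are primitives of currents in the class $\rho$, whose total mass is at most that of $\dif u$ and $\dif u'$.
So $u'' := \max(u, u')$ is also the primitive of a minimizer.
The connected leaves $\{u = 0\}$ and $\{u'' = 0\}$ bound nested sets and contain $x$, so they agree by (G4).
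The same is true of $\{u' = 0\}$.
By equivariance, $u = u'$ on the dense set $u^{-1}(\Gamma)$, hence everywhere.

\subsubsection{Existence of singular points}
Let $B$ be a small closed ball about a lift of $x_i$, where $u_0 = t_i$.
Fix $\tau > 0$ so small that for $|t - t_i| \leq \tau$, $\{u_0 = t\}$ meets $\partial B$ transversely, in a small graph over the link of $\Cone_i$.
By homogeneity, $B \cap \{u_0 > t_i - \tau\}$ is star-shaped.
On the other hand, $B \cap \{u_0 > t_i + \tau\}$ retracts radially to its intersection with $\partial B$, which has the homotopy type of $\Sph^{p_i}$.

By Lemma \ref{convergence}, for $g$ near $g_0$ the leaves $L_t$ with $|t - t_i| \leq \tau$ are regular near $\partial B$ and transverse to it.
Moreover, $B \cap E_{t_i - \tau}$ is contractible, while $B \cap E_{t_i + \tau}$ is not.
Suppose that none of these leaves has a singular point in $B$.
Since $t \mapsto E_t$ is continuous, (G3) then shows that $L_t \cap B$ varies continuously in $C^1$.
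So the homotopy type of $B \cap E_t$ is locally constant in $t$, a contradiction.
Hence there is a singular point near each $x_i$.

\subsubsection{Counting the singular points}
By Lemma \ref{convergence}, along an approximating sequence all singular points converge to the $x_i$.
Suppose that two distinct singular points converge to the same $x_i$, and rescale by their distance.
By Lemma \ref{blowup}, the two superlevel sets converge to nested sets $E \subseteq E'$, bounded by standard cones.
We may take their vertices to be $0$ and $v \neq 0$.
Blowing down gives $E \subseteq E' - v$, so $E' = E + v$ by (G4).
By scaling, $E \subseteq E + sv$ for all $s > 0$, so $\normal \cdot v$ does not change sign on $\partial E$.
But $E = -E$, so $\normal$ is odd and $\normal \cdot v = 0$.
This is impossible for a cone with an isolated singularity.

Finally, suppose that along an approximating sequence the singular point near $x_i$ has a tangent cone which is not congruent to $\Cone_i$.
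By (Q2), these cones stay a definite distance from the rotations of $\Cone_i$.
By a diagonal argument, their limit is a singular cone which arises as in the proof of Lemma \ref{blowup}, and is therefore a rotation of $\Cone_i$.
This contradiction finishes the proof of Theorem \ref{stability}.

\section{Persistence of singularities}\label{applications section}
\subsection{Proof of Theorem \ref{main}}
Choose $2\beta < \alpha < \alpha' < \alpha_d$.
Scaling $\rho$ only scales its minimizers, so by Theorem \ref{existence} we may assume that $\rho$ contains a $C^{2, \alpha'}$ model $(\omega_0, g_0)$ with the two stated cones.
Let $\mathscr U$ be the set of smooth metrics in a small $C^{2, \alpha}$ ball about $g_0$.
It is open in $C^3$, and it is nonempty because $g_0 \in C^{2, \alpha'}$ is a $C^{2, \alpha}$ limit of smooth metrics.
Theorem \ref{stability} gives both conclusions for every $g \in \mathscr U$.

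\subsection{Consequences}
\begin{proof}[Proof of Corollary \ref{measure corollary}]
The classes which contain a nowhere vanishing closed form make up an open cone.
It is nonempty if $M$ fibers over $\Sph^1$, and contains every nonzero class if $M = \TT^d$.
Let $b := b_1(M)$. By hypothesis, we can choose $\beta$ with $1/(b - 1) < \beta < \alpha_d/2$.
Suppose that $\rho$ is not $\beta$-Diophantine, and is not a multiple of an integral class.
Then $\rho/|\rho|$ lies within $|k|^{-1 - \beta}$ of $k/|k|$ for infinitely many $k \in H^1(M, \ZZ)$.
Since $\sum_{k \neq 0} |k|^{-(1 + \beta)(b - 1)} < \infty$, such classes form a null set by the Borel--Cantelli lemma.

For the last assertion, fix a countable base for the $C^3$ topology on smooth metrics.
Each of the sets supplied by Theorem \ref{main} contains a nonempty member of the base, and a countable union of null sets is null.
\end{proof}

\begin{proof}[Proof of Corollary \ref{integral corollary}]
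Let $\dif u$ be the minimizer for $(g, \rho)$, and let $x \in L_t$ be a singular point.
In codimension $1$, an area-minimizing integral cycle also minimizes mass in its real class \cite[\S5]{Federer}.
So the currents $(|\rho|/|\rho_j|)S_j$ are minimizers in classes which converge to $\rho$.
The least mass is a norm on $H^1(M, \RR)$, hence continuous, so by uniqueness these currents converge weakly to $\dif u$.
On a small ball about $x$ they have primitives $v_j \to u$ in $L^1$.
Since $\{u = t\}$ is null, $\{v_j > t\} \to \{u > t\}$.
The boundary of $\{v_j > t\}$ is a union of sheets of $S_j$.
If $\Two_{S_j}$ were bounded along a subsequence, $L_t$ would be regular at $x$. This proves the first claim.

Suppose that a continuous closed $n$-form $\Omega$, of comass at most $1$, calibrates $\dif u$.
By the coarea formula, $\Omega$ restricts to the area form on the regular part of almost every leaf.
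By continuity of $t \mapsto E_t$, it does so on every leaf.
Then the unit normal of $L_t$ extends continuously to $x$, which is impossible since the tangent cones there are not hyperplanes.
Compare \cite[\S4]{AB06}.
\end{proof}

\appendix
\section{Geometric measure theory}\label{GMT}
\subsection{Minimizing sets}
A set is \dfn{minimizing} in a ball if it minimizes perimeter among its compactly supported modifications there.
We use the open representative, whose boundary is the support of the perimeter measure.
The following facts are standard; see \cite{Giusti, Maggi}.
Their constants are uniform for metrics which are uniformly positive and bounded in $C^{2, \alpha}$.
Indeed, minimizing sets for such metrics are uniformly almost minimizing in coordinates, and the higher estimates follow from Schauder theory.

\begin{enumerate}
\item[(G1)] If $u$ has least gradient, then $\{u > t\}$ and $\{u \geq t\}$ are minimizing for every $t$ \cite[Theorem 1]{BDG}.
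\item[(G2)] Let $E$ be minimizing, $x \in \partial E$, and $r$ small. Then $\mathcal H^n(\partial E \cap B(x, r))$ is comparable to $r^n$, and both $E$ and its complement have volume comparable to $r^d$ in $B(x, r)$. Regular points are dense in $\partial E$. By the first variation formula, no nonempty compact relatively open subset of $\partial E$ lies in a small ball.
\item[(G3)] Let $E_j$ be minimizing for metrics which are bounded in $C^{2, \alpha}$ and converge in $C^2$. A subsequence converges in $L^1_{\mathrm{loc}}$ to a minimizing set $E$. The boundaries converge locally in the Hausdorff sense. Near each regular point of $\partial E$, $\partial E_j$ is a single graph, which converges in $C^3$.
\item[(G4)] Let $E \subseteq E'$ be minimizing for a smooth metric, and let $x \in \partial E \cap \partial E'$. Then $E = E'$ near $x$ \cite{Simon}. If one of the boundaries is regular at $x$, this also holds for $C^{2, \alpha}$ metrics: the tangent cones of the other lie in a half-space, so it too is regular at $x$, and Hopf's maximum principle applies.
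\end{enumerate}

Fix $r_* > 0$ less than the injectivity radius of $g_*$.
The \dfn{regularity scale} $\rs(x)$ of $\partial E$ at $x$ is the supremum of those $r \leq r_*$ such that $\partial E \cap B(x, r)$ is regular and satisfies $|\Two| \leq 1/r$.
It is $0$ at singular points. In $\RR^d$ we take $r_* = \infty$.
The regularity scale is $1$-Lipschitz, and is continuous under the convergence in (G3); compare \cite[Lemma 2.4]{CMS}.

\subsection{Quadratic cones}
Let $\Cone = \Cone^{p, q}$, where $p, q \geq 2$ and $p + q \geq 6$.
Then $\Cone$ is area-minimizing, and $|\Two_\Cone|^2 = (n - 1)/|x|^2$.
The following results are due to Hardt and Simon \cite{HS} and Simon and Solomon \cite{SS}; they are collected in \cite[\S\S2--3]{ES}.

\begin{enumerate}
\item[(Q1)] The two sides of $\Cone$ contain smooth, $O(p + 1) \times O(q + 1)$-invariant, area-minimizing hypersurfaces $H_\pm$, on which $x \cdot \normal \neq 0$, and whose dilates foliate those sides. After a dilation, $H_\pm$ is, outside a ball, the normal graph over $\Cone$ of $\pm |x|^{-\kappa}(1 + O(|x|^{-\epsilon}))$ for some $\epsilon > 0$. This expansion may be differentiated twice.
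\item[(Q2)] Every Jacobi field on $\Cone$ which is homogeneous of degree $1$ is induced by a rotation. By (G3) and the implicit function theorem on the link, every minimizing cone with vertex $0$ which is close enough in $L^1(B_1)$ to one side of $\Cone$ is therefore a rotation of that side.
\item[(Q3)] If a minimizing boundary in $\RR^d$ has $\Cone$ as a tangent cone at infinity, then it is congruent to $\Cone$ or to a dilate of $H_+$ or $H_-$.
\end{enumerate}

\end{document}
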